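# CONTINUITY AND PERIODICITY OF OPTIMALLY DENSE PACKINGS OF HYPERBOLIC 3-SPACE

Claude

*Autonomous unpublished manuscript*

**Abstract**

The optimal density of packings of hyperbolic space by balls of radius $r$ is defined through invariant measures on a space of packings. In the plane it is known to be continuous in $r$ and to be the supremum of the densities of periodic packings. Both statements have been open in every higher dimension. We prove both in dimension three, with an explicit modulus of continuity, and show that every invariant measure can be approximated by periodic ones. The tool is a substitute for dilations, obtained by deforming a long stack of ideal octahedra.

Subject Classification: 52C17, 52A40, 57K32, 37A15

## 0. Introduction

A single packing of hyperbolic space $\mathbb H^n$ need not have a density in any reasonable sense. Bowen and Radin [BoR1, BoR2] overcame this by optimizing over isometry invariant probability measures on packings. They showed that the maximum is attained, and that almost every packing drawn from an ergodic optimal measure has that density about every center. They also showed that, for all but countably many radii, no periodic packing of equal balls is optimal.

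Two basic questions about the resulting optimal density were raised by Bowen [Bow]. Is it a continuous function of the radius? Can every invariant measure be approximated by periodic ones, so that the optimal density is the supremum of the densities of periodic packings? The second question asks whether the probabilistic theory agrees with the classical problem of packing balls in closed manifolds. Bowen answered both affirmatively for $n=2$. They are recorded as open for every $n\ge3$ in the recent work of Bowen, Michelen and Perkins [BMP], which uses the planar answers to prove a phase transition for hard disks.

In this paper we answer both questions affirmatively for $n=3$. The optimal density is continuous, with modulus of continuity $O(\log\log(1/\epsilon)/\log(1/\epsilon))$ (Theorem 2). Periodic measures are dense for every radius, and their symmetry groups can be found inside any prescribed cocompact lattice (Theorem 4). It follows that the optimal density is approached in the finite covers of any one closed hyperbolic 3-manifold, and that it can be computed to any desired accuracy.

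We follow the plan of [Bow], which is first to move the balls slightly apart and then to use the room gained to approximate by periodic packings. The ergodic theory needed for the second step is available in dimension three, from work of Kechris [Kec], Bowen and Tucker-Drob [BoT] and Agol [Ago]. The missing step was the first, since the rigidity of hyperbolic 3-manifolds leaves no evident way to expand a packing. Our main contribution is Theorem 1. It provides a map, equivariant for a lattice, which is nearly a local isometry and yet strictly shortens distances away from a set of arbitrarily small relative volume.

Two ideas in its proof come from elsewhere. The deformation we use is a reflective Dehn filling in the sense of Thurston; see [KeS, §5]. The principle that pushing the mirrors of a reflection group inward produces a contraction is used by Danciger, Guéritaud and Kassel [DGK]; see also [LaL] for contractions between three-dimensional reflection groups. What is new is a lattice whose mirrors can be pushed inward nearly everywhere, by arbitrarily small amounts.

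## I. Making room between the balls

We begin with two examples which show what is needed, and then describe the polyhedron on which the paper rests.

**Example 1 (dilations).**

In Euclidean space a dilation by the factor $1+\epsilon$ separates all the balls of a packing, at a cost in density of order $\epsilon$. In $\mathbb H^n$ one can still stretch the rays from a point by this factor. But at distance $s$ from the point, volume is then multiplied by about $e^{(n-1)\epsilon s}$, so all the density is lost.

**Example 2 (branched homotheties).**

In the plane Bowen [Bow] replaces dilations by branched coverings. The following variant shows the mechanism. Push the three sides of an ideal triangle slightly inward, to get a compact triangle with small angles. Given a packing, record the centers which lie in each reflected copy of the small triangle, and place them in the corresponding copy of the ideal triangle. Thin gaps open along the sides, so centers in different triangles move apart.

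In $\mathbb H^3$ the faces of a polyhedron must be moved without changing its dihedral angles. For a compact Coxeter polyhedron this is impossible, except by an isometry. Ideal vertices give some freedom, but of an awkward kind. Four faces meet at an ideal vertex of a right-angled polyhedron, and if two opposite ones are pushed in until they cross, the other two are forced apart. So some face must move outward near the vertex. The next example confines this effect to a small region.

**Example 3 (a stack of octahedra).**

We use the hyperboloid model of $\mathbb H^3$ in $\mathbb R^4$, with $\langle x,y\rangle=-x_0y_0+x_1y_1+x_2y_2+x_3y_3$. Put

$$o(s)=(\cosh s,0,0,\sinh s),\qquad e(s)=(\sinh s,0,0,\cosh s),$$

and let $\mathcal O=o(0)$ be the origin. Let $b_1,b_2,b_3$ be unit vectors in the $(x_1,x_2)$-plane with $\langle b_i,b_j\rangle=-1/2$ for $i\ne j$. Define $\ell>0$ by $\cosh \ell=2$, so that $\sinh\ell=\sqrt3$.

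Fix an integer $K\ge1$. For $0\le k\le K$ and $j=1,2,3$ let

$$v_{kj}=o(k\ell)-(-1)^kb_j,\qquad N_{kj}=o(k\ell)+2(-1)^kb_j,\tag{1}$$

and let $N_-=-e(0)$ and $N_+=e(K\ell)$. The $v_{kj}$ are null vectors. For $i\ne j$,

$$\langle v_{ki},v_{kj}\rangle=\langle v_{ki},v_{k+1,j}\rangle=-3/2,\qquad \langle v_{kj},v_{k+1,j}\rangle=-3 .$$

Hence the six vectors $v_{kj}$, $v_{k+1,j}$ are the vertices of a regular ideal octahedron $Q_k$. Two opposite faces of $Q_k$ lie in the planes $S_k=e(k\ell)^\perp$ and $S_{k+1}$. For $i\ne j$ we also have

$$\langle v_{ki},N_{kj}\rangle=\langle v_{k\pm1,j},N_{kj}\rangle=0,$$

and all other products $\langle v,N_{kj}\rangle$ with vertices $v$ are negative. So the other six faces of $Q_k$ lie in the planes $N_{kj}^\perp$ and $N_{k+1,j}^\perp$, and

$$P=Q_0\cup\dots\cup Q_{K-1}$$

is the convex polyhedron defined by $\langle x,N_{kj}\rangle\le0$ and $\langle x,N_\pm\rangle\le0$. We call its faces $F_{kj}$ and $F_\pm$. The face $F_{kj}$ lies in $Q_{k-1}\cup Q_k$, where a term with index out of range is omitted. The pairs of faces which share an edge are

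$$\{F_{ki},F_{k+1,j}\}\ \ (i\ne j),\qquad \{F_-,F_{0j}\},\qquad \{F_+,F_{Kj}\},\tag{2}$$

and each pair is orthogonal.

By Poincaré's theorem [Rat, §7.1], the reflections in the faces of $P$ generate a discrete group $W$ with fundamental domain $P$. The defining relations of $W$ say that the generators are involutions and that the pairs (2) commute.

We now move the faces. Choose positive numbers $a_0,\dots,a_K$. For $t\ge0$ let $u_k(t)=2e^{ta_k}$, and define $0=s_0(t)<s_1(t)<\dots<s_K(t)$ by

$$\cosh\big(s_{k+1}(t)-s_k(t)\big)=\tfrac12u_k(t)u_{k+1}(t).\tag{3}$$

Put

$$N_{kj}(t)=o(s_k(t))+u_k(t)(-1)^kb_j,\qquad N_-(t)=-e(0),\qquad N_+(t)=e(s_K(t)).\tag{4}$$

These vectors are spacelike, and at $t=0$ they are the vectors above. By (3), the pairs corresponding to (2) are orthogonal for every $t$. Therefore the reflections in the vectors (4) define a homomorphism

$$\rho_t:W\to \mathrm{Isom}(\mathbb H^3),$$

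and $\rho_0$ is the inclusion. We will not need $\rho_t$ to be faithful or discrete.

A dot denotes the derivative at $t=0$. The face $F_{kj}$ moves inward at a point $z$ precisely when $\langle z,\dot N_{kj}\rangle>0$. The following computation is the heart of the paper.

**Lemma 1.** *Let $z\in F_{kj}$. If $k=0$ then $\langle z,\dot N_{0j}\rangle\ge a_0$. If $k\ge1$ then*

$$\langle z,\dot N_{kj}\rangle=\frac23\,a_k\,|\langle z,v_{k-1,j}\rangle|+\frac2{\sqrt3}\,A_k\,\langle z,e(k\ell)\rangle,\tag{5}$$

*where $A_k=a_0+2(a_1+\dots+a_{k-1})$.*

Proof. Write $o=o(k\ell)$ and $e=e(k\ell)$. Since $\langle z,N_{kj}\rangle=0$, we have $2(-1)^k\langle z,b_j\rangle=-\langle z,o\rangle$. Differentiating (4) therefore gives

$$\langle z,\dot N_{kj}\rangle=-a_k\langle z,o\rangle+\dot s_k\langle z,e\rangle .\tag{6}$$

This settles the case $k=0$, because $\dot s_0=0$ and $-\langle z,o\rangle\ge1$.

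Differentiating (3) gives $\sqrt3(\dot s_{k+1}-\dot s_k)=2(a_k+a_{k+1})$. Hence $\dot s_k=\frac2{\sqrt3}(a_k+A_k)$ for $k\ge1$. Also $v_{k-1,j}=2o-\sqrt3\,e+(-1)^kb_j$, so

$$\langle z,v_{k-1,j}\rangle=\tfrac32\langle z,o\rangle-\sqrt3\langle z,e\rangle .$$

This number is negative, as $v_{k-1,j}$ is a future-pointing null vector. Substituting in (6) gives (5). ∎

The first term of (5) is positive. The second can be negative, and it dominates near the vertex $v_{k-1,j}$. However, it involves only $a_0,\dots,a_{k-1}$. So if the sequence $a_k$ increases rapidly, the face $F_{kj}$ moves inward everywhere except far out in one cusp. The two end faces do not move inward, but in a long stack they affect only a small fraction of the volume.

## II. Continuity and periodicity

### a. Invariant measures

Let $\mathcal G$ be the group of orientation preserving isometries of $\mathbb H^3$, let $d$ be the metric, and let $B_r$ be the open ball of radius $r$ about $\mathcal O$. We identify a packing by balls of radius $r$ with its set of centers. Thus the space of packings $\Sigma_r$ consists of the subsets of $\mathbb H^3$ whose points are at least $2r$ apart. It is compact and metrizable in the topology of convergence on bounded sets, and $\Sigma_{r'}\subset\Sigma_r$ for $r'>r$.

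Let $\mathcal M_r$ be the set of $\mathcal G$-invariant Borel probability measures on $\Sigma_r$, in the weak* topology. For $\mu\in\mathcal M_r$, the expected number of centers in a Borel set $E$ is $\delta(\mu)\,vol(E)$ for some constant $\delta(\mu)$. This constant depends continuously on $\mu$. The probability that the origin is covered by a ball is $\delta(\mu)\,vol(B_r)$.

**Definition 1.** The "optimal density" for radius $r$ is

$$D(r)=\delta(r)\,vol(B_r),\qquad\text{where}\quad \delta(r)=\max_{\mu\in\mathcal M_r}\delta(\mu).$$

Note: As in [Bow, BMP], we do not require packings to be relatively dense, as [BoR1, BoR2] do. This does not change $D(r)$, because an invariant random packing can be filled up invariantly. To do so, repeatedly take an independent Poisson process and add those of its points which are farther than $2r$ from all other points present.

We will use a standard averaging operation. Let $\Gamma\subset\mathcal G$ be a lattice and let $\nu$ be a $\Gamma$-invariant probability measure on $\Sigma_r$. Choose $C$ with law $\nu$, and independently choose $g$ from the normalized Haar measure on a fundamental domain for $\Gamma\backslash\mathcal G$. The law $\bar\nu$ of $g^{-1}C$ belongs to $\mathcal M_r$. The map $\nu\mapsto\bar\nu$ is affine and continuous, and it fixes $\mathcal M_r$. The number $\delta(\bar\nu)$ is the expected number of centers per unit volume of $\Gamma\backslash\mathbb H^3$.

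**Definition 2.** Suppose $\Gamma$ is cocompact and $\nu$ is the point mass at a $\Gamma$-invariant packing. We then call $\bar\nu$ the "periodic measure" of that packing.

### b. Dilating a measure

The following theorem is our substitute for dilations. We prove it in section III.

**Theorem 1.** *For every $R\ge1$ there is a constant $c\ge 2$ with the following property. Let $K\ge c$ be an integer, and let $P$ and $W$ be as in Example 3. Then there are an open subset $U$ of the interior of $P$, a homomorphism $\rho:W\to\mathrm{Isom}(\mathbb H^3)$ taking reflections to reflections, and a smooth map $\Phi:WU\to\mathbb H^3$, such that:*

*i) $\Phi(wp)=\rho(w)\Phi(p)$ for all $w\in W$ and $p\in WU$;*

*ii) $\Phi$ is injective on $U$, and $vol(U)\ge vol(\Phi U)\ge(1-c/K)\,vol(P)$;*

*iii) if $p,q\in WU$ and $0<d(p,q)<R$, then*
$$0<d(\Phi p,\Phi q)\le(1-K^{-9K})\,d(p,q);$$

*iv) if $p\in wU$, $q\in WU$ and $d(p,q)<R$, then*
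$$d(\Phi q,\ \rho(w)w^{-1}q)\le K^{-K}.$$

Since $\Phi$ contracts, pulling a packing back by $\Phi$ spreads its centers apart.

**Proposition 1.** *Let $R$ and $c$ be as in Theorem 1, let $r\le R/3$, and let $\mu\in\mathcal M_r$. For $K\ge c$ put $r_K=r(1+K^{-9K})$. There are measures $\mu_K\in\mathcal M_{r_K}$ with*

$$\delta(\mu_K)\ge(1-c/K)\,\delta(\mu).\tag{7}$$

*Every limit point of the sequence $\mu_K$ gives the same distribution as $\mu$ to the set of centers in $B_R$.*

Proof. For $C\in\Sigma_r$ let $C^*=\Phi^{-1}(C)$. Let $p,q$ be distinct points of $C^*$. If $d(p,q)<R$, then by iii) $\Phi p$ and $\Phi q$ are distinct points of $C$, and

$$d(p,q)\ge \frac{2r}{1-K^{-9K}}\ge2r_K .$$

Otherwise $d(p,q)\ge3r\ge2r_K$. So $C^*\in\Sigma_{r_K}$.

Now let $C$ have law $\mu$, and let $W^+=W\cap\mathcal G$. We have $\rho(W^+)\subset\mathcal G$, and $wC^*=(\rho(w)C)^*$ by i). So the law of $C^*$ is invariant under the lattice $W^+$. Let $\mu_K$ be its average. By i) and ii), the expected number of points of $C^*$ in any tile $wP$ is $\delta(\mu)\,vol(\Phi U)$. This gives (7).

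For the last statement, fix the reflection $\sigma$ in some face of $P$. Choose $g$, independently of $C$, from the normalized Haar measure on the fundamental domain $\{g\in\mathcal G: g\mathcal O\in P\cup\sigma P\}$. Let $w\in\{1,\sigma\}$ be such that $g\mathcal O\in wP$, and put $h=\rho(w)w^{-1}g$. Then $h\in\mathcal G$ is independent of $C$. Hence

$$X_K=g^{-1}C^*\quad\text{and}\quad Y_K=h^{-1}C$$

have laws $\mu_K$ and $\mu$ respectively.

With probability at least $1-c/K$ we have $g\mathcal O\in wU$. In that case, let $x\in X_K\cap B_R$ and apply iv) with $p=g\mathcal O$ and $q=gx$. It shows that $x$ lies within $K^{-K}$ of the point $h^{-1}\Phi(q)$, which belongs to $Y_K$.

Consequently every subsequential limit in law $(X,Y)$ of the pairs $(X_K,Y_K)$ satisfies $X\cap B_R\subset Y$ almost surely. By (7) and the continuity of $\delta$, the expected number of points of $X$ in $B_R$ is at least that of $Y$. So $X\cap B_R=Y\cap B_R$ almost surely. ∎

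Letting $R\to\infty$ gives the following.

**Corollary 1.** *For every $r>0$, the union of the spaces $\mathcal M_{r'}$ with $r'>r$ is dense in $\mathcal M_r$.*

We can now answer the first question.

**Theorem 2.** *The optimal density $D(r)$ of ball packings of $\mathbb H^3$ is continuous on $(0,\infty)$. More precisely, for every $r_0>0$ there are $c_0,\epsilon_0>0$ such that*

$$\big|D\big((1+\epsilon)r\big)-D(r)\big|\le c_0\,\frac{\log\log(1/\epsilon)}{\log(1/\epsilon)}\tag{8}$$

*whenever $0<r\le r_0$ and $0<\epsilon\le\epsilon_0$.*

Proof. Take $R=\max(1,3r_0)$, and let $K$ be the largest integer with $K^{-9K}\ge\epsilon$. For small $\epsilon$ we have $K\ge c$, and $K$ is at least a constant multiple of $\log(1/\epsilon)/\log\log(1/\epsilon)$.

The function $\delta(r)$ is nonincreasing. Applying Proposition 1 to an optimal measure, we get

$$\delta(r)\ge\delta\big((1+\epsilon)r\big)\ge\delta(r_K)\ge(1-c/K)\,\delta(r).$$

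Also $vol(B_{(1+\epsilon)r})/vol(B_r)=1+O(\epsilon)$, uniformly for $r\le r_0$. Since $D(r)\le1$, the left side of (8) is at most $c/K+O(\epsilon)$. ∎

### c. Periodic packings

A countable residually finite group has Kechris's property MD if each of its actions on a standard nonatomic probability space, preserving the measure, is a weak limit of actions which factor through finite groups [Kec]. Bowen and Tucker-Drob proved that fundamental groups of virtually fibered closed hyperbolic 3-manifolds have this property [BoT, Theorem 1.4 and the remarks following it]. Agol proved that every closed hyperbolic 3-manifold is virtually fibered [Ago].

A shift invariant measure is the law of the names of a finite partition in some action. For an action which factors through a finite group, the law of the names is finitely supported. So these results take the following form.

**Theorem 3 [BoT, Ago].** *Let $\Gamma\subset\mathcal G$ be a torsion-free cocompact lattice and let $A$ be a finite set. Every shift invariant probability measure on $A^\Gamma$ is a weak\* limit of finitely supported shift invariant probability measures.*

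Applied to packings, this theorem produces periodic packings of slightly smaller balls, because the centers must be rounded to a discrete set. Corollary 1 lets us keep the radius, and so answer the second question.

**Theorem 4.** *Let $r>0$ and let $\Gamma\subset\mathcal G$ be any cocompact lattice. Consider the periodic measures of those packings in $\Sigma_r$ which are invariant under finite index subgroups of $\Gamma$. Their convex combinations are dense in $\mathcal M_r$, and every ergodic measure in $\mathcal M_r$ is a limit of individual ones.*

Proof. Passing to a subgroup of finite index, we may assume $\Gamma$ is torsion-free. By Corollary 1 it is enough to approximate a measure $\mu\in\mathcal M_{r'}$ with $r'>r$.

Let $0<\eta<r'-r$. Partition a bounded Borel fundamental domain for $\Gamma$ into finitely many cells of diameter less than $\eta$, and mark one point in each. Translate the cells and the marked points by $\Gamma$, and let $Z$ be the set of all marked points.

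Given a packing in $\Sigma_{r'}$, move each center to the marked point of its cell. The result is a subset of $Z$ whose points are at least $2r'-2\eta>2r$ apart. This operation takes $\mu$ to a $\Gamma$-invariant measure $\nu_\eta$ on $\Sigma_r$. As $\eta\to0$ we have $\nu_\eta\to\mu$, and hence $\bar\nu_\eta\to\mu$. It remains to approximate $\bar\nu_\eta$ for fixed $\eta$.

The space of subsets of $Z$ is a shift space $A^\Gamma$, with $A$ finite. By Theorem 3, $\nu_\eta$ is a limit of finitely supported invariant measures on this space. Given any subset of $Z$, delete all those points which are at distance less than $2r$ from another of its points. This defines a continuous equivariant map from $A^\Gamma$ to $\Sigma_r$, which is the identity on the support of $\nu_\eta$.

Therefore $\nu_\eta$ is a limit of finitely supported $\Gamma$-invariant measures on $\Sigma_r$. Each packing in the support of such a measure is invariant under a subgroup of finite index. So the averages of these measures are convex combinations of periodic measures of the required kind, and they converge to $\bar\nu_\eta$.

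Finally, the ergodic measures are the extreme points of $\mathcal M_r$. By Milman's theorem, the extreme points of a compact convex set lie in the closure of any subset whose convex hull is dense. ∎

The density of a periodic measure is the fraction of a fundamental domain covered by the balls [BoR2, Proposition 1]. So we obtain a description of $D(r)$ which makes no mention of measures.

**Corollary 2.** *Let $M$ be any closed hyperbolic 3-manifold and let $r>0$. Then $D(r)$ is the supremum, over the finite covers $M'$ of $M$, of the fraction of the volume of $M'$ that can be covered by a packing of balls of radius $r$.*

Note: By [BoR1], this supremum is not attained, except for at most countably many $r$.

**Corollary 3.** *There is an algorithm which, given rational $r>0$ and $\epsilon>0$, computes $D(r)$ to within $\epsilon$.*

Proof. Let $\Gamma\subset\mathcal G$ be a torsion-free subgroup of finite index in the reflection group of the right-angled dodecahedron, written with algebraic matrices. We generate lower and upper bounds converging to $\delta(r)$, and stop when they are close enough.

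For the lower bounds, enumerate the packings which are invariant under finite index subgroups of $\Gamma$, have centers with algebraic coordinates, and have all distances strictly greater than $2r$. Each candidate requires a finite check. By Theorems 2 and 4, $\delta(r)$ is the supremum of their numbers of centers per unit volume.

For the upper bounds, let $\eta<r$ be a positive rational number. Construct a locally finite $\Gamma$-invariant set $Z$ of algebraic points which comes within $\eta$ of every point of $\mathbb H^3$. Let $\delta_\eta$ be the greatest number of centers per unit volume of a $\Gamma$-invariant random subset of $Z$ lying in $\Sigma_{r-\eta}$. Moving centers to $Z$, and averaging, show respectively that

$$\delta(r)\le\delta_\eta\le\delta(r-\eta).$$

Now maximize instead over distributions on the separated subsets of a large finite part of $Z$, requiring only that the marginals be consistent with $\Gamma$-invariance. This is a finite linear program, whose value is at least $\delta_\eta$. By compactness these values tend to $\delta_\eta$ as the finite part exhausts $Z$. The infimum of all the values, over all $\eta$, is $\delta(r)$. ∎

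## III. Proof of Theorem 1

Fix $R\ge1$. In this section $c$ denotes positive constants which depend only on $R$ and may change from line to line, and $K$ is assumed large in terms of $R$. We use the deformation of Example 3 with

$$a_k=K^{3k},\qquad t=K^{-8K},\qquad \rho=\rho_t .\tag{9}$$

For $x\in P$ let

$$m(x)=\min_{k,j}|\langle x,v_{kj}\rangle| .$$

Each function $\log|\langle\,\cdot\,,v_{kj}\rangle|$ is a Busemann function, so $\log m$ is 1-Lipschitz. Define the thick part $T$ of $P$, and the set $U\subset T$, by

$$T=\{x\in P:\ m(x)\ge1/K\},$$

$$U=\{x\in P:\ m(x)>e^R/K,\ \ d(x,\partial P)>1/K,\ \ d(x,F_-\cup F_+)>R\}.$$

The octahedra $Q_k$, together with their vertex vectors, are all congruent. Every point of $Q_k$ is within a bounded distance of a ray from its center to some vertex $v$. Along that ray $|\langle\,\cdot\,,v\rangle|$ is a constant times $e^{-s}$, where $s$ is arclength. It follows that

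$$d(z,o(k\ell))\le\log K+c\qquad\text{for } z\in T\cap(Q_{k-1}\cup Q_k).\tag{10}$$

In particular $T\subset B_{cK}$.

**Lemma 2.** *We have $vol(P\setminus U)\le c$, while $vol(P)=K\,vol(Q_0)$.*

Proof. There are $3(K+1)$ vertices. At each vertex $v$, the part of $P$ where $|\langle x,v\rangle|\le e^R/K$ lies in a cusp with rectangular cross section and has volume at most $c/K^2$. The area of $\partial P$ is at most $cK$, so the points of $P$ within $1/K$ of $\partial P$ have volume at most $c$. Finally, $d(S_0,S_k)=k\ell$, so the points within $R$ of an end face lie in a bounded number of octahedra. ∎

**Lemma 3.** *If $z\in T\cap F_{kj}$, then $\langle z,\dot N_{kj}\rangle\ge 1/(2K)$.*

Proof. For $k=0$ this is contained in Lemma 1. For $k\ge1$ we have $A_k\le4a_k/K^3$. By (10), $|\langle z,e(k\ell)\rangle|=\sinh d(z,S_k)\le cK$. So (5) gives

$$\langle z,\dot N_{kj}\rangle\ge a_k\Big(\frac2{3K}-\frac c{K^2}\Big)\ge\frac1{2K}.\qquad\blacksquare$$

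The next lemma shows that nearby points in different tiles are brought closer together by the deformation.

**Lemma 4.** *Let $x,y\in U$ and $w\in W$, with $w\ne1$ and $d(x,wy)<R$. Then*

$$d(\rho(w)y,\ wy)\le K^{-2K}\tag{11}$$

*and*

$$\cosh d(x,\rho(w)y)\le\cosh d(x,wy)-t/K^2.\tag{12}$$

Proof. Put $y'=wy$. Since $U$ is open and the conclusions are closed conditions, we may assume that the segment $[x,y']$ meets no edge of the tiling by copies of $P$. It then passes through distinct tiles

$$P=w_0P,\ w_1P,\ \dots,\ w_nP=wP,\qquad w_i=w_{i-1}\sigma_i,$$

where $\sigma_i$ is the reflection in a face $F_i$ of $P$. It crosses $w_{i-1}F_i$ at a point $z_i$.

The folding map $\mathbb H^3\to P$ is 1-Lipschitz and fixes $x$. So $w_{i-1}^{-1}z_i$ is a point of $F_i$ at distance less than $R$ from $x$. By the definition of $U$,

$$w_{i-1}^{-1}z_i\in T\cap F_i,\qquad F_i\ne F_\pm.\tag{13}$$

We first reduce to a computation of derivatives. Let $\|\cdot\|$ denote the Euclidean norm on $\mathbb R^4$ and the corresponding operator norm, so that $\|g\|=e^{d(\mathcal O,g\mathcal O)}$ for an isometry $g$. From (13) and $T\subset B_{cK}$ we get $d(\mathcal O,w_i\mathcal O)\le cK$. Thus $x$, $y'$ and all the $w_i^{\pm1}$ have norm at most $e^{cK}$. The tiles $w_iP$ contain disjoint balls of a fixed radius lying in $B_{cK}$, so also $n\le e^{cK}$.

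On the interval $[0,t]$ we have $ta_K\le1$. By (3) and (4), the $q$-th derivative of each moving normal vector $N$ has norm at most $a_K^q\,e^{cK}$ on this interval, for $q=0,1,2$. Also $\langle N,N\rangle\ge1$. Hence the same bounds hold for the moving reflections. Taylor's theorem gives

$$w_{i-1}\,\rho(\sigma_i)\sigma_i\,w_{i-1}^{-1}=I+tY_i+E_i,\qquad \|Y_i\|\le a_Ke^{cK},\quad \|E_i\|\le t^2a_K^2e^{cK},$$

where $Y_i$ is the derivative of the left side at parameter $0$.

The product of the left sides, for $i=1,\dots,n$ in order, is $\rho(w)w^{-1}$. Since $ta_K=K^{-5K}$, which is much smaller than $e^{-cK}$, we obtain

$$\rho(w)w^{-1}=I+t\sum_{i=1}^nY_i+E,\qquad \|E\|\le t^2a_K^2e^{cK}=t\,K^{-2K}e^{cK}.\tag{14}$$

In particular $\|\rho(w)y-y'\|\le K^{-5K}e^{cK}$. The hyperbolic distance between two points of the hyperboloid is at most their Euclidean distance, so (11) follows.

Now we compute. Let $\xi_i$ be the image under $w_{i-1}$ of the moving outward unit normal of $F_i$. The reflection in $\xi_i$ is $p\mapsto p-2\langle p,\xi_i\rangle\xi_i$. Differentiating this formula gives

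$$Y_ip=2\langle p,\xi_i\rangle\dot\xi_i-2\langle p,\dot\xi_i\rangle\xi_i ,$$

with $\xi_i$ evaluated at parameter $0$ from here on. Therefore

$$\langle x,Y_iy'\rangle=2\,\langle\,\alpha x+\beta y',\ \dot\xi_i\,\rangle,\qquad \alpha=\langle y',\xi_i\rangle,\quad\beta=-\langle x,\xi_i\rangle.\tag{15}$$

The segment $[x,y']$ crosses the plane $\xi_i^\perp$ in the direction of $\xi_i$. This plane meets the interior of no tile, so it is at distance at least $1/K$ from both $x$ and $y'$. Hence $\alpha,\beta\ge1/K$.

The vector $\alpha x+\beta y'$ is a positive combination of $x$ and $y'$ which is orthogonal to $\xi_i$. So it equals $\lambda z_i$ for some $\lambda>0$, and the reverse triangle inequality gives $\lambda\ge\alpha+\beta\ge2/K$. The vectors $N_{kj}$ have length $\sqrt3$, so (13) and Lemma 3 give $\langle z_i,\dot\xi_i\rangle\ge1/(2\sqrt3K)$. Substituting in (15),

$$\langle x,Y_iy'\rangle\ge\frac2{\sqrt3\,K^2}\qquad\text{for every } i.$$

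Since $n\ge1$, equation (14) now yields

$$\cosh d(x,\rho(w)y)=-\langle x,\rho(w)w^{-1}y'\rangle\le\cosh d(x,y')-\frac{2t}{\sqrt3\,K^2}+t\,K^{-2K}e^{cK}.$$

For large $K$ this implies (12). ∎

**Proof of Theorem 1.** It remains to shorten distances within a single tile, by so little that the gain in Lemma 4 survives.

Let $\kappa=1-K^{-9K}$, and let $\psi:\mathbb H^3\to\mathbb H^3$ be the diffeomorphism which shrinks each ray from $\mathcal O$ by the factor $\kappa$. At distance $s$ from $\mathcal O$, its differential has singular values $\kappa$ and, twice, $\sinh(\kappa s)/\sinh s\le\kappa$. So $\psi$ is $\kappa$-Lipschitz. Since $U\subset B_{cK}$, on $U$ we have

$$d(\psi x,x)\le cK^{1-9K},\qquad 1-cK^{1-9K}\le \mathrm{Jac}\,\psi\le1.\tag{16}$$

The translates of $U$ are disjoint, so we may define

$$\Phi(wx)=\rho(w)\psi(x),\qquad w\in W,\ x\in U.$$

Property i) holds by definition. Property ii) follows from (16) and Lemma 2.

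By i), it suffices to prove iii) and iv) when $p=x\in U$. Write $q=wy$ with $y\in U$. Then iv) asserts that $d(\Phi q,q)\le K^{-K}$. This follows from (16) and, if $w\ne1$, from (11).

If $w=1$, then iii) holds because $\psi$ is injective and $\kappa$-Lipschitz. Suppose $w\ne1$. By (12) and the mean value theorem,

$$d(x,\rho(w)y)\le d(p,q)-\frac{K^{-8K-2}}{\sinh R}.$$

Using (16) at both $x$ and $y$, we get, for large $K$,

$$d(\Phi p,\Phi q)\le d(p,q)-\frac{K^{-8K-2}}{\sinh R}+cK^{1-9K}\le d(p,q)-RK^{-9K}\le\kappa\,d(p,q).$$

Finally, $p$ and $q$ lie in different tiles, each more than $1/K$ from the boundary of its tile, so $d(p,q)>2/K$. By iv), $\Phi$ moves each of them by at most $K^{-K}$. Hence $\Phi p\ne\Phi q$, and the proof is complete. ∎

## IV. Summary

The optimal density of [BoR1, BoR2] is defined by invariant measures, and beyond the plane it was not known whether it varies continuously or whether actual packings of closed manifolds come close to it. We have shown that in $\mathbb H^3$ both are true for every radius. The reason is that $\mathbb H^3$, in spite of the rigidity of its lattices, admits approximate dilations. These expand different parts of space by amounts of very different orders of magnitude, each layer of the stack making up for the compression caused by the layers below it.

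Our results are confined to dimension three. Theorem 1 uses the flexibility of three-dimensional cusps, and Theorem 3 uses fibrations of 3-manifolds. For $n\ge4$ we do not settle either question. A natural test case is the radius in $\mathbb H^4$ for which the centers can be placed at the vertices of a tiling by regular simplices. That packing attains Böröczky's bound [Bör], and we do not know whether the optimal density jumps when the radius is increased.
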